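\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{Ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\prim}{\mathrm{prim}}
\newcommand{\Olim}{\Omega_{\mathrm{lim}}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Pic}{Pic}

\title[Calabi--Yau hypersurfaces and their derived categories]{Calabi--Yau hypersurfaces are determined by their derived categories}
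\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the reconstruction of a smooth hypersurface of degree $n+2$ in $\PP^{n+1}$, $n\ge3$, from its Hodge structure and from its derived category. In the first part, we prove a Torelli theorem in which the deformation type is not prescribed: a very general such hypersurface is determined by its rational Hodge structure among all $n$-dimensional Calabi--Yau varieties with canonical singularities. The proof follows the unknown variety along a Tyurin degeneration and recovers its equation by induction on $n$.

In the second part, we deduce that a smooth projective variety derived equivalent to any smooth Calabi--Yau hypersurface of dimension at least three is isomorphic to it. In particular, no smooth quintic threefold has a nontrivial Fourier--Mukai partner, which answers a question of Ouchi. Together with the theorem of Bondal and Orlov, this leaves quartic surfaces as the only smooth hypersurfaces that can fail to be determined by their derived categories.
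\end{abstract}

\maketitle

\section{Introduction}

A basic problem about the derived category $D^b(X)$ of a smooth projective variety is to decide when it determines $X$. Bondal and Orlov \cite{BO} showed that it does if $K_X$ or $-K_X$ is ample, by using the Serre functor to single out the points. If $K_X$ is trivial, the Serre functor is a shift, and $X$ may have nontrivial \emph{Fourier--Mukai partners}: smooth projective varieties $Y\not\cong X$ with $D^b(Y)\simeq D^b(X)$. This happens even for Calabi--Yau threefolds of Picard number one. The partner may lie in the same deformation family \cite{OR,BCP} or in a different one \cite{BC}.

Lin, Rennemo and Zhang \cite{LRZ} approach reconstruction in two stages, from the category to Hodge theory and from Hodge theory to the variety. They extract part of the Jacobian ring from the Kuznetsov component, and prove a categorical Torelli theorem for most Fano hypersurfaces whose degree does not divide the number of variables. They leave open the divisible case, where the category is Calabi--Yau. We consider the case where the degree equals the number of variables, so that the Kuznetsov component is the whole derived category. We ask for reconstruction in the sense of Bondal and Orlov, with no assumption on the second variety.

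\begin{Ques}\label{q:main}
Let $X\subset\PP^{n+1}$ be a smooth hypersurface of degree $n+2$.
\begin{enumerate}
\item Does $D^b(X)$ determine $X$ among all smooth projective varieties?
\item If $X$ is very general, does its Hodge structure determine it among all Calabi--Yau varieties of dimension $n$?
\end{enumerate}
\end{Ques}

For quintic threefolds, (1) is posed in \cite[Problem 1.5(1)]{Ouchi}. Both answers are negative for $n=2$. We show that both are positive for all $n\ge3$.

\subsection{Derived categories of hypersurfaces}

\begin{thm}[=Theorem \ref{thm:derived}]\label{thm:A}
Let $X\subset\PP^{n+1}_\CC$ be a smooth hypersurface of degree $n+2$, with $n\ge3$. If $Y$ is a smooth projective variety and $D^b(Y)\simeq D^b(X)$ as $\CC$-linear triangulated categories, then $Y\cong X$.
\end{thm}

Hypersurfaces of other degrees are covered by \cite{BO}, and complex elliptic curves have no nontrivial partners. We obtain the following.

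\begin{cor}
A smooth complex hypersurface of positive dimension in projective space has no nontrivial Fourier--Mukai partner, unless it is a quartic surface.
\end{cor}

The exception is necessary, as the count of partners of K3 surfaces of Picard number two shows \cite{HLOY}.

\subsection{A Torelli theorem across deformation types}
By a \emph{Calabi--Yau variety} we mean a normal projective variety with canonical singularities and trivial canonical sheaf.

\begin{thm}[=Theorem \ref{thm:torelli}]\label{thm:B}
Let $X\subset\PP^{n+1}$ be a very general hypersurface of degree $n+2$, with $n\ge3$. Let $Y$ be a Calabi--Yau variety of dimension $n$, with a resolution $\widetilde Y$. If there is a nonzero morphism of Hodge structures $H^n_\prim(X,\QQ)\to H^n(\widetilde Y,\QQ)$, then $Y\cong X$.
\end{thm}

Jacobian ring methods compare two given equations. Here $Y$ comes with no equation, and the task is to find one. We deform $X$ and $Y$ together, and let $X$ break into a hyperplane and a hypersurface $Q$ of degree $n+1$. These meet in a Calabi--Yau hypersurface $S$ of dimension $n-1$. The proof then has four steps.
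\begin{enumerate}
\item By the minimal model program, $Y$ also breaks into two pieces. They meet in a variety $S'$ with the same periods as $S$, so $S'\cong S$ by induction if $n\ge4$.
\item For $n=3$ the induction fails, and $S'$ could be a K3 surface of any degree. An inequality for Hodge norms shows that $S'$ must acquire a node whenever $S$ does. This forces $S'\cong S$.
\item Once $S'\cong S$, the variety $Y$ is birational to a weighted complete intersection of codimension two, with two unknown weights.
\item The asymptotics of the volume and of the periods determine the weights and then the equation.
\end{enumerate}
Singular varieties are allowed in Theorem \ref{thm:B} because the induction produces them.

\subsection{Further questions}
The analogue of Theorem \ref{thm:B} fails for intersections of four quadrics in $\PP^7$, which share their periods with nodal double octics (compare \cite{Add}). Those double octics are singular, so the following remains plausible.

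\begin{Ques}
Does Theorem \ref{thm:A} hold for all smooth Calabi--Yau complete intersections of dimension at least three in projective space?
\end{Ques}

\subsection{Related work}
The closest result is due to Ouchi \cite{Ouchi}, who proves Theorem \ref{thm:A} when $X$ and $Y$ are both assumed to be quintic threefolds. He combines Voisin's generic Torelli theorem for quintics \cite{V99} with Morimura's theorem on deforming equivalences \cite{Morimura}. Lin and Zhang \cite{LZ} prove a deformation theorem for Kuznetsov components, and use it with \cite{V22} to compare two Fano hypersurfaces of the same large degree. We take the passage from general to arbitrary $X$ from these papers. When $Y$ is itself a hypersurface, Theorem \ref{thm:B} is the generic Torelli theorem, proved by Voisin for $n=3$ and for large $n$ \cite{V99,V22}. We do not use these two results, but we do use Donagi's theorem \cite{Don} for $Q$.

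Proving Torelli theorems at the boundary of moduli goes back to Friedman \cite{Fri}, and degenerations into two pieces were studied by Tyurin \cite{Tyu}. Lemma \ref{lem:calabi} is Calabi's rigidity argument \cite{Cal}. The last step of Lemma \ref{lem:linear} is an equimeasurability argument in the style of \cite{Rud,CY}. The local model in Section \ref{sec:K3} is the Seiberg--Witten geometry of \cite{SW,KKLMV}.

\subsection{Organization of the paper}
Section \ref{sec:partners} states the version of Theorem \ref{thm:B} for families. Section \ref{sec:tyurin} contains the estimates on degenerations. Steps (1) and (2) occupy Sections \ref{sec:mmp} and \ref{sec:K3}, and steps (3) and (4) occupy Section \ref{sec:equation}. Section \ref{sec:final} proves Theorems \ref{thm:A} and \ref{thm:B}.

\section{Hodge partners}\label{sec:partners}

Throughout, $e=n+1$. The cohomology and periods of a Calabi--Yau variety are taken on a resolution. We put $\langle\xi,\xi'\rangle=i^{n^2}\int\xi\wedge\bar\xi'$ and write $\|\xi\|$ for the Hodge norm of a primitive class. Thus $\|\Omega\|^2=\langle\Omega,\Omega\rangle$ for a holomorphic $n$-form $\Omega$.

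Let $U_n$ be the space of forms of degree $n+2$ that define smooth hypersurfaces in $\PP^{n+1}$, with $n\ge2$. For $b\in U_n$, let $X_b$ be the hypersurface and $\Omega_b$ its residue $n$-form. Let $\TT$ be the variation of Hodge structure $H^n_\prim(X_b,\CC)$. We use the following standard facts.
\begin{itemize}
\item The derivatives of $\Omega_b$ span $\TT$. The Zariski closure of any finite index subgroup of the monodromy group contains $\mathrm{Sp}(\TT)$ or $\mathrm{SO}(\TT)$ \cite{Bea}.
\item A very general $X_b$ has $\Pic X_b=\ZZ H$ and no nontrivial automorphisms.
\item Birational minimal models are isomorphic in codimension one. Hence, if $X_b$ has Picard number one, every birational map from $X_b$ to a Calabi--Yau variety is an isomorphism.
\end{itemize}

\begin{defn}
Let $B$ be a smooth irreducible variety with a dominant morphism to $U_n$. A \emph{Hodge partner} is a flat projective family $\cY\to B$ of Calabi--Yau varieties of dimension $n$, with an algebraic generator $\Omega'$ of $\omega_{\cY/B}$, such that $\|\Omega'_b\|=\|\Omega_b\|$ for all $b\in B$.
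\end{defn}

\begin{thm}\label{thm:family}
If $n\ge3$ and $\cY\to B$ is a Hodge partner, then $Y_b\cong X_b$ for general $b\in B$.
\end{thm}

The proof ends in Section \ref{sec:equation}. We may replace $B$ by an open subset of a finite cover, and $\cY$ by a crepant birational model, and we do so without comment. The locus where $Y_b\cong X_b$ is a countable union of constructible sets. By slicing, we may therefore assume that $B\to U_n$ is generically finite.

\begin{lem}\label{lem:calabi}
Let $\cY$ be a Hodge partner, with $n\ge2$. Let $\TT'\subset H^n(\widetilde Y_b,\CC)$ be the smallest local subsystem containing $\Omega'$. There is an isomorphism of polarized complex variations $\iota\colon\TT\to\TT'$ with $\iota(\Omega)=\Omega'$.
\end{lem}

\begin{proof}
By \cite{Del}, the primitive cohomology of $\widetilde Y_b$ is a direct sum of irreducible complex variations. The line $H^{n,0}$ lies in one summand, which must be $\TT'$. So $\langle\,,\rangle$ is nondegenerate on $\TT'$.

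On a small ball, $\langle\Omega_b,\Omega_{b'}\rangle$ and $\langle\Omega'_b,\Omega'_{b'}\rangle$ are holomorphic in $b$, antiholomorphic in $b'$, and equal for $b=b'$. They are therefore equal. By nondegeneracy, $\Omega_b\mapsto\Omega'_b$ extends to a linear isometry. Analytic continuation makes it an isomorphism of local systems. It preserves Hodge types, because an irreducible local system carries at most one polarizable variation up to a shift of types \cite{Del}.
\end{proof}

\begin{lem}\label{lem:q}
If $n\ge3$, the fibres of a Hodge partner satisfy $H^1(Y_b,\cO)=0$.
\end{lem}

\begin{proof}
Otherwise $Y_b$ has a finite \'etale cover $A\times Y'$, with $A$ an abelian variety of positive dimension \cite{Kaw}. The periods of $\Omega'$ span the same space of functions as the products of a period of $A$ and a period of $Y'$.

If the periods of $Y'$ span a line, the period map of $X_b$ has rank at most $n(n+1)/2$. This contradicts the local Torelli theorem. If the periods of $A$ span a line, then $\TT$ is a rank one twist of a subvariation of $H^{\dim Y'}(\widetilde Y')$. This is impossible, since $\TT$ has $n+1$ nonzero Hodge components.

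So there are independent periods $\alpha_1,\alpha_2$ of $A$ and $\beta_1,\beta_2$ of $Y'$. The relation $(\alpha_1\beta_1)(\alpha_2\beta_2)=(\alpha_1\beta_2)(\alpha_2\beta_1)$ puts all the points $[\Omega_b]\in\PP(\TT)$ on a quadric of rank at most four. But their Zariski closure is invariant under $\mathrm{Sp}(\TT)$ or $\mathrm{SO}(\TT)$, so it lies on no such quadric.
\end{proof}

\section{Tyurin degenerations}\label{sec:tyurin}

\subsection{The neck}

\begin{defn}
A \emph{Tyurin degeneration} is a flat projective family $\cY\to\Delta$ over a disc, with a generator $\Omega$ of $\omega_{\cY/\Delta}$, such that:
\begin{enumerate}
\item $Y_t$ is a Calabi--Yau variety for $t\ne0$;
\item $Y_0=V_1\cup V_2$ has normal crossings along a smooth connected variety $S=V_1\cap V_2$, and has canonical singularities elsewhere.
\end{enumerate}
\end{defn}

Near a point of $S$, the family has an equation $xy=t^\ell F(z,t)$ with $F(z,0)\not\equiv0$. Here $z$ are coordinates on $S$, and $x,y$ cut out $S$ in $V_1,V_2$ respectively. We call $\ell$ the \emph{length}. The functions $F(z,0)$ define a section $F$ of $N_{S/V_1}\otimes N_{S/V_2}$. Up to a factor $1+O(|x|+|y|+|t|)$ we have $\Omega=d\log x\wedge\Omega_S$, for a volume form $\Omega_S$ on $S$.

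The boundary of a tubular neighbourhood of $S$ in $V_1$ is a circle bundle over $S$. It lies in the smooth locus of the family, so it can be moved into $Y_t$. Restriction to this bundle, integration over the circles and projection to primitive cohomology give a flat map
\[
\Res\colon H^n(\widetilde Y_t,\CC)\to H^{n-1}_\prim(S,\CC).
\]
The function $\Res\Omega_t$ is holomorphic at $t=0$, with value $2\pi i[\Omega_S]$.

Let $\mu$ be the probability measure on $S$ proportional to $|\Omega_S|^2$. Fix Hermitian metrics on the two normal bundles, and put
\[
M(F)=\int_S\log\|F\|^2\,d\mu,\qquad
\phi(V_1)=\lim_{\rho\to0}\Big(\log\rho^{-2}-\frac1{2\pi\|\Omega_S\|^2}\int_{V_1\cap\{\|x\|>\rho\}}|\Omega|^2\Big),
\]
where $|\Omega|^2=i^{n^2}\Omega\wedge\bar\Omega$. Define $\phi(V_2)$ in the same way. Each $\phi(V_i)$ depends only on the pair $(V_i,S)$ and on the metric. Rescaling the metric by a constant $\lambda$ changes it by a multiple of $\log\lambda$.

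\begin{prop}\label{prop:neck}
Let $\cY$ be a Tyurin degeneration.
\begin{enumerate}
\item With $\Phi=M(F)+\phi(V_1)+\phi(V_2)$, we have
\[
\|\Omega_t\|^2=2\pi\|\Omega_S\|^2\big(\ell\log|t|^{-2}-\Phi+o(1)\big).
\]
\item Let $\widetilde Y_t\to Y_t$ be an isomorphism over the smooth locus. Let $\eta\in H^n(\widetilde Y_t,\CC)$ be annihilated by the polarization of $\cY$ and by an ample class on $\widetilde Y_t$. Then, uniformly in $\eta$,
\[
\frac{\|\eta\|^2}{\|\Res\eta\|^2}\ \ge\ (1-o(1))\,\frac{\|\Omega_t\|^2}{2\|\Res\Omega_t\|^2}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
(1) Fix a small $\rho$, and consider the neck $\{\|x\|<\rho,\ \|y\|<\rho\}$. Outside the neck, $(\cY,Y_0)$ is plt. So the integral of $|\Omega_t|^2$ there tends to the corresponding integral over $Y_0$, as one sees on a log resolution (see \cite{BJ}).

Inside the neck we use a partition of unity on $S$. Up to a relative error $O(\rho)$ in the radii, the fibre over $z\in S$ is the annulus $|t|^\ell\|F(z,t)\|/\rho<\|x\|<\rho$. The error terms $|x|$ and $|y|$ in the density contribute $O(\rho)$, and the term $|t|$ contributes $o(1)$. The function $\int\log\|F(z,t)\|\,d\mu$ is continuous in $t$. The neck therefore has volume
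\[
2\pi\|\Omega_S\|^2\big(\ell\log|t|^{-2}-M(F)-2\log\rho^{-2}+O(\rho)+o(1)\big).
\]
Add the two parts and let $\rho\to0$.

(2) Put $L=\ell\log|t|^{-1}$. By (1), the right side is asymptotic to $L/2\pi$. Use the Fubini--Study metric of a projective embedding, fix a small $\epsilon$, and consider the region $|t|^\ell/\epsilon<|x|<\epsilon$.

There $Y_t$ is the graph $y=t^\ell F/x$. Its tangent space is thus the orthogonal sum of two parts: a subspace $O(\epsilon)$-close to $TS$ on which $dx=0$, and a complex line on which $|d\log x|\gtrsim1/\epsilon$. Two choices of $x$ differ by a unit modulo $t^\ell$. So the functions $\log|x|$ can be patched to a function $\varrho=\log|x|+O(1)$ with $d\varrho=d\log|x|+O(\epsilon|d\log x|)$.

Let $\chi$ be a function of $\varrho$ which increases from $0$ to $1$ across the region, with slope at most $(1+o(1))/L$. Let $\pi$ be the nearest point projection to $S$, and let $\gamma$ be the harmonic form $*\overline{\Res\eta}$ on $S$. The form $\theta=d\chi\wedge\pi^*\gamma$ is closed and has compact support in the region. Since the Dirichlet integral on an annulus is conformally invariant,
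\[
\|\theta\|_{L^2}^2\le(1+O(\epsilon)+o(1))\frac{2\pi}L\|\Res\eta\|^2,
\qquad\text{while}\qquad
\Big|\int\eta\wedge\theta\Big|=\|\Res\eta\|^2.
\]
Add to the metric a sufficiently small multiple of a K\"ahler metric in the given ample class. The estimate persists, and the harmonic representative of $\eta$ has $L^2$ norm $\|\eta\|$. Now apply the Cauchy--Schwarz inequality and let $\epsilon\to0$.
\end{proof}

\subsection{Weighted complete intersections}
Let $n\ge3$, and let $S=\{g(z)=0\}\subset\PP^n$ be smooth of degree $e$. We write $[A/g^k]\in H^{n-1}_\prim(S)$ for Griffiths residues, so that $[\Omega_S]=[1/g]$. For $1\le r_1,r_2\le e$, consider Tyurin degenerations in $\PP(1^e,r_1,r_2)$ of the form
\begin{equation}\label{eq:model}
xy=t^\ell F(z),\qquad g(z)+\sum_{j\ge1}x^jh_j(z)+\sum_{j\ge1}y^jk_j(z)=0.
\end{equation}
The forms $F,g,h_j,k_j$ depend holomorphically on $t$, and $F$ has degree $r_1+r_2$. We take $\Omega$ to be the residue form. The subscript $t$ is written only where the dependence matters.

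\begin{lem}\label{lem:tube}
For the family \eqref{eq:model},
\[
\tfrac1{2\pi i}\Res\Omega_t=[1/g_t]+2t^\ell[Fh_1k_1/g^3]+O(t^{\ell+1}).
\]
\end{lem}

\begin{proof}
Let $G$ be the left side of the second equation. Up to a constant, a period of $\Res\Omega_t$ is the integral of $dz\,dx\,dy/((xy-t^\ell F)G)$ over a product. The factors are a Leray tube in $\{g\ne0\}\subset\CC^e$ and two small circles in $x$ and $y$. Expand $(xy-t^\ell F)^{-1}=\sum_i t^{\ell i}F^i/(xy)^{i+1}$. The constant term of $1/G$ in $x,y$ is $1/g_t$, and the coefficient of $xy$ is $2h_1k_1/g^3$.
\end{proof}

Fix $g$. The component $V_1=\{g+\sum x^jh_j=0\}$ is not a cone over $S$, so some $h_j$ is nonzero. Let $P(r)$ be the weighted projective space of nonzero tuples $(h_j)$ with $\deg h_j=e-jr$, modulo $x\mapsto\lambda x$. For $r=1$ we first normalize $h_1$ modulo the partials of $g$, by a substitution $z\mapsto z+xv$, and we omit the cone. Such substitutions do not change $\phi(V_1)$.

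\begin{lem}\label{lem:psh}
In an algebraic family of components $V_1$ with $g$ fixed, the function $\phi(V_1)$ is real analytic and plurisubharmonic on a dense Zariski open set of parameters.
\end{lem}

\begin{proof}
Complete the family to degenerations $xy=tF_*$, $y=g+\sum x^jh_j$, with $F_*$ fixed and general. For $t\neq0$, the function $-\log\|\Omega_t\|^2$ is plurisubharmonic in the parameters, by Griffiths' curvature formula. By Proposition \ref{prop:neck}(1),
\[
-\log|t|^{-2}\cdot\log\frac{\|\Omega_t\|^2}{2\pi\|\Omega_S\|^2\log|t|^{-2}}\longrightarrow\phi(V_1)+\text{const}.
\]
On a Zariski open set, the nilpotent orbit theorem \cite{Sch} shows that the convergence is locally uniform and that the limit is real analytic.
\end{proof}

\subsection{The standard degeneration of hypersurfaces}
Let $Z$ be the space of pairs $\beta=(G,F)$, where $G=g+\sum x^jh_j$ has degree $e$ and $F(z)$ has degree $e+1$, such that
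\[
Q=\{G=0\}\subset\PP^{n+1},\qquad S=\{g=0\}\subset\PP^n,\qquad C=\{g=F=0\}
\]
are smooth. Put $X_{q,\beta}=\{xG=qF\}$. This is \eqref{eq:model} with $t=q$, $\ell=1$, $(r_1,r_2)=(1,e)$ and $k_1=-1$. The map $(q,\beta)\mapsto xG-qF$ dominates $U_n$.

A small resolution of the total space is semistable, with central fibre $Q\cup\mathrm{Bl}_C\PP^n$. Its monodromy logarithm satisfies $N^2=0$, and the limit mixed Hodge structure on $\TT$ has
\begin{equation}\label{eq:gr}
\begin{gathered}
\gr^W_{n+1}=H^{n-1}_\prim(S)(-1),\qquad \gr^W_{n-1}=H^{n-1}_\prim(S),\\
\gr^W_n=H^n_\prim(Q)\oplus H^{n-2}_\prim(C)(-1).
\end{gathered}
\end{equation}
Put $\tau=\frac1{2\pi i}\log q$. Then $e^{-\tau N}\Omega$ is holomorphic at $q=0$; we call its value $\Olim(\beta)$. Let $\cN\subset Z$ be a small slice through a general point, mapping isomorphically to the local moduli space of the triples $(Q,S,C)$.

\begin{lem}\label{lem:limit}\leavevmode
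\begin{enumerate}
\item The vectors $\Olim(\beta)$ and $N\Olim(\beta)$, for $\beta\in\cN$, span $\TT$.
\item The map $(\tau,\beta)\mapsto[e^{\tau N}\Olim(\beta)]$ is an immersion of $\CC\times\cN$ into $\PP(\TT)$.
\item For fixed $g$, the form $dd^c\Phi$ is strictly positive at general points of $P(1)\times|(e+1)H|$.
\end{enumerate}
\end{lem}

\begin{proof}
The class of $\Olim$ in $\gr^W_{n+1}$ is a fixed multiple of $[\Omega_S]$. Let $v=(\dot G,\dot F)$ be a tangent vector with $\dot g=0$. Then $\partial_v\Olim\in W_n$. Restricting to the complements of $S$ in the two components, we find that its class in $\gr_n^W$ is, up to nonzero constants,
\[
\Big(\big[(\dot G/x)/G^2\big],\ \operatorname{res}_C(\dot F\,\Omega_S/F)\Big).
\]
This class has type $(n-1,1)$. It vanishes only if $\dot G/x$ lies in the Jacobian ideal of $G$ and $\dot F\in\CC F$ modulo $g$. This means that $v$ is zero in $P(1)\times|(e+1)H|$.

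By Proposition \ref{prop:neck}(1), we have $\langle\Olim,\Olim\rangle=-2\pi\|\Omega_S\|^2\Phi$. So (3) follows from the Hodge--Riemann relations on $\gr^W_n$.

For (2), examine the derivative successively in $\gr^W_{n+1}$, $\gr^W_n$ and $\gr^W_{n-1}$. It is injective by local Torelli for $S$, the computation above, and $N\Olim\ne0$.

For (1), the span is an $N$-stable local subsystem over $Z$. It surjects onto $\gr^W_{n+1}$, so it contains $W_{n-1}$. It meets both summands of $\gr_n^W$, and these are irreducible.
\end{proof}

The classes $[1/\tilde g]$, for $\tilde g$ near $g$, form a smooth conical germ with tangent space $F^{n-2}H^{n-1}_\prim(S)$. Since $e\ge4$, we have $\Jac(g)_{2e}\ne0$. So for general $\beta$ the class $[Fh_1/g^3]$ is not tangent to this germ. Choose a holomorphic function $f$, homogeneous of degree zero, which vanishes on the germ and has nonzero derivative in that direction. By Lemma \ref{lem:tube},
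\begin{equation}\label{eq:f}
f(\Res\Omega_{q,\beta})=c_1(\beta)\,q+O(q^2),\qquad c_1(\beta)\ne0.
\end{equation}
For any family \eqref{eq:model} with the same $g$ at $t=0$, the same lemma gives $f(\Res\Omega_t)=O(t^\ell)$.

\section{Degeneration of a Hodge partner}\label{sec:mmp}

We begin with two lemmas on log Calabi--Yau pairs.

\begin{lem}\label{lem:smooth}
Let $(V,S)$ be a plt pair with $K_V+S$ Cartier and $S$ smooth. Then $V$ is smooth along $S$.
\end{lem}

\begin{proof}
The different is integral and has coefficients less than one, so it is zero. Thus $V$ is smooth at the codimension one points of $S$.

By \cite{BCHM}, there is a small modification $V^+\to V$ on which minus the transform $S^+$ is relatively ample. The pair $(V^+,S^+)$ is plt, so $S^+$ is normal and $S^+\to S$ is crepant. As $S$ is smooth, $S^+\to S$ is an isomorphism. Every contracted curve has negative intersection with $S^+$, so it lies in $S^+$. Hence $V^+=V$, and $S$ is $\QQ$-Cartier.

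Take the local index one cover of the divisor $S$ at a point. The preimage of $S$ is normal, and it is \'etale over $S$ in codimension one. By purity it is \'etale. It has a single point over the chosen one, so the cover is trivial. Thus $S$ is a smooth Cartier divisor.
\end{proof}

\begin{lem}\label{lem:segment}
Let $(\cW,D)$ be a $\QQ$-factorial dlt pair, projective over a germ of a smooth curve, with $K_\cW+D\sim0$. Assume that the special fibre $W_0$ is reduced and that $D\ge W_0$ is reduced. Assume also that the dual complex of $D$ is a segment with ends $D_1,D_2$, whose interior vertices are components of $W_0$.
\begin{enumerate}
\item There is a birational contraction to a $\QQ$-factorial model which contracts exactly the interior components.
\item Let $(\cW',D_1+D_2)$ be a projective crepant model on which $D_2$ is $\QQ$-Cartier and meets $D_1$. Then $E=D_1\cap D_2$ is irreducible, and it is the only lc centre other than $D_1$ and $D_2$. The pairs $(D_i,E)$ are plt, with $K_{D_i}+E\sim0$.
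\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $I$ be the sum of the interior components. The dlt pair $(\cW,D-W_0+I)$ has log canonical divisor linearly equivalent to $I$, and $I$ does not support the whole fibre. Its minimal model program terminates and contracts exactly $I$ \cite[Theorem 1.8]{Bir}.

(2) The intersection has pure codimension two. At the generic point of a component $E$, the pair is an lc surface with two boundary branches, hence toric. The toric valuations form an arc of lc places joining $D_1$ to $D_2$. The space of all lc places, up to scaling, is the dual complex. So this arc is all of it, and $E$ is the only further lc centre.

It follows that $(\cW',D_1)$ is plt, so $D_1$ is normal. The divisor $D_2$ is Cohen--Macaulay \cite[Corollary 5.25]{KM} and regular in codimension one, so it is normal too. The differents are integral, and the last assertion follows by adjunction.
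\end{proof}

From now on, $\cY$ is a Hodge partner of dimension $n\ge3$. If $n\ge4$, we assume Theorem \ref{thm:family} in dimension $n-1$. Let $\Bbbk$ be the algebraic closure of $\CC(Z)$. Pull $\cY$ back to the standard degeneration, and choose a place above $q=0$. After a base change $q=t^a$, the family is defined over the henselization of $\Bbbk[t]$ at $t=0$.

We make our constructions over this ring and spread them out. They then give families of degenerations over an open subset $Z'$ of a finite cover of $Z$.

\begin{prop}\label{prop:two}
After increasing $a$, the Hodge partner has a model which is a Tyurin degeneration with generator $\Omega'$. Its length $\ell$ and double locus $S'$ satisfy
\begin{equation}\label{eq:vol}
\ell\,\|\Omega_{S'}\|^2=a\,\|\Omega_S\|^2.
\end{equation}
If $n\ge4$, then $S'\cong S$. If $n=3$, then $S'$ is a K3 surface of Picard number one over $\Bbbk$.
\end{prop}

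\begin{proof}
By \cite[Theorem 2]{KNX} and a dlt modification, there is a $\QQ$-factorial dlt model $(\cY,Y_0)$ with $Y_0$ reduced and $K_\cY\sim0$. The volume of a generator grows like $(\log|t|^{-1})^{m}$, where $m$ is the dimension of the dual complex \cite{BJ}. On the other hand,
\[
\|\Omega'\|^2=\|\Omega\|^2\sim2\pi a\|\Omega_S\|^2\log|t|^{-2}.
\]
So $\Omega'$ is a generator, and the dual complex is a connected graph.

Its vertices have valence at most two \cite[Proposition 4.37]{Kol}. By Lemma \ref{lem:q} and \cite{KK}, we have $H^1(Y_0,\cO)=0$, so the graph has no cycle. It is therefore a segment. Lemma \ref{lem:segment} gives a model with $Y_0=V_1\cup V_2$, in which $S'=V_1\cap V_2$ is a Calabi--Yau variety.

At the generic point of $S'$ this model is $xy=t^\ell$. So the segment has $\ell$ edges, and each corresponds to a stratum birational to $S'$, with the same residue. The leading coefficient of the volume is the sum of the contributions of the edges \cite{BJ}. This gives \eqref{eq:vol}.

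After rescaling $\Omega_{S'}$, the family $S'\to Z'$ is thus a Hodge partner of dimension $n-1$. For $n\ge4$, induction gives $S'\cong S$. For $n=3$, Lemma \ref{lem:calabi} shows that the second cohomology of a resolution of $S'$ contains an irreducible variation with Hodge numbers $(1,19,1)$. The minimal resolution is then a K3 surface of Picard number one, so it equals $S'$.

In both cases $S'$ is smooth, and $V_1,V_2$ are smooth along $S'$ by Lemma \ref{lem:smooth}. The fibre $Y_0$ is Cohen--Macaulay and has normal crossings at the generic point of $S'$. It is therefore the pushout of $V_1$ and $V_2$ along $S'$.
\end{proof}

By \eqref{eq:vol} and Lemma \ref{lem:calabi}, there is an isomorphism of variations
\[
j\colon H^{n-1}_\prim(S,\CC)\to H^{n-1}_\prim(S',\CC),\qquad j[\Omega_S]=[\Omega_{S'}].
\]
It multiplies the Hodge norm by a constant. By irreducibility, it also multiplies the intersection form by a constant.

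\begin{lem}\label{lem:res}
For every Tyurin model as in Proposition \ref{prop:two}, we have $\Res\circ\,\iota=j\circ\Res$.
\end{lem}

\begin{proof}
The difference is a flat map whose value on $\Omega$ tends to zero as $t\to0$. It therefore annihilates $\Olim$ and $N\Olim$. Apply Lemma \ref{lem:limit}(1).
\end{proof}

\section{The double locus for quintic threefolds}\label{sec:K3}

In this section $n=3$. Take a very general line in the space of pairs $(G,F)$. The quartics $S$ along it form a Lefschetz pencil. At a nodal member, $Q$ is smooth and $F$ does not vanish at the node. Paths in the line can be lifted to its preimage in $Z'$, so $j$ can be continued along them. A \emph{root} is a vector of square $-2$.

\begin{lem}\label{lem:root}
For every vanishing cycle $\delta$ of the pencil, $j(\delta)$ is proportional to a root of $H^2_\prim(S',\ZZ)$.
\end{lem}

\begin{proof}
Let $u$ be a coordinate on the line, centred at the nodal member $S_0$. Pass to a local cover $u=w^\kappa$, with $\kappa$ even and sufficiently divisible. The family $S'$ has trivial monodromy around $w=0$. Its polarized limit $S'_0$ is thus a K3 surface with at most Du Val singularities.

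The period point of $S'_0$ is very general in $j(\delta)^\perp$. So if $S'_0$ is singular, the lemma follows. We assume that $S'_0$ is smooth and derive a contradiction.

\emph{Step 1: extending the components over $w=0$.} Let $\mathcal L$ be a polarization of the Tyurin model, and let $V$ be $V_1$ or $V_2$. After a base change in $w$, a crepant modification of $(V,S')$ has a $\QQ$-factorial dlt model $(\cV,\cS+V_0)$, with $V_0$ reduced and $K_\cV+\cS\sim0$ \cite{KNX}.

By adjunction, $\cS$ is a dlt minimal model of a family of K3 surfaces with trivial monodromy. Hence $\cS\cap V_0$ is irreducible and is a minimal lc centre. All minimal lc centres have the same dimension \cite[Theorem 4.40]{Kol}, so the dual complex is a graph. As before its valences are at most two. It is therefore a segment with $\cS$ at one end.

Contract the interior by Lemma \ref{lem:segment}. Then pass to the relative canonical model of the plt pair $(\cV,\cS+\epsilon\mathcal D)$, where $\mathcal D$ is the closure of a general member of a multiple of $\mathcal L|_V$; this model exists by \cite[Theorem 1.1]{HX}. Now the generic fibre is $V$, and a multiple of $\mathcal L$ extends to an ample line bundle.

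By Lemma \ref{lem:segment}(2), the special fibre $(V_0,\cS\cap V_0)$ is plt. Since $S'$ has Picard number one, $\cS$ is its polarized model, so $\cS\cap V_0=S'_0$. By Lemma \ref{lem:smooth}, $V_0$ is smooth along $S'_0$.

\emph{Step 2: a degeneration with double locus $S'_0$.} Glue the two extensions along $\cS$. This gives a flat projective family over the $w$-disc. Embed it by a large multiple of $\mathcal L$, and lift the sections in the $t$-direction. The coordinates of the resulting point of the Hilbert scheme are algebraic power series $\sum_if_i(w)t^i$, with $f_0$ regular at $w=0$. By Eisenstein's theorem, $f_i$ has a pole of order $O(i)$ at $w=0$.

Substitute $t=w^\nu s$ with $\nu\gg0$. We get a flat family over a bidisc in $(w,s)$, which is the glued family over $s=0$ and the Hodge partner over $ws\ne0$. Its restriction to the arc $s=w$ is a Tyurin degeneration with double locus $S'_0$. On this arc $q=w^p$, with $p$ as large as we like.

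Lemma \ref{lem:res} holds over $ws\neq0$ by flat continuation. The classes in $\TT'$ are annihilated by all relative polarizations, because $\Omega'$ is. So Proposition \ref{prop:neck} applies, and $\iota$ and $j$ transfer it to the quintics over the arc. We obtain
\begin{equation}\label{eq:ineq}
\frac{\|\eta\|^2}{\|\Res\eta\|^2}\ge(1-o(1))\frac{\|\Omega\|^2}{2\|\Res\Omega\|^2}\asymp\log|w|^{-1}
\qquad\text{for all }\eta\in\TT.
\end{equation}
Residues are measured here in the limit Hodge structure of $S_0$.

\emph{Step 3: the quintics violate \eqref{eq:ineq}.} The terms of the series in the proof of Lemma \ref{lem:tube} have poles in $u$ whose order grows at most linearly. For $p\gg0$ it follows that $\Res\Omega\to2\pi i[\Omega_{S_0}]$. Integrating over the part of the neck away from the node gives
\[
\|\Omega\|^2\ge(1-o(1))\,4\pi p\,\|\Omega_{S_0}\|^2\log|w|^{-1}.
\]
So the middle term of \eqref{eq:ineq} is at least $(1-o(1))\frac p{2\pi}\log|w|^{-1}$.

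Near the node, slice the quintic by the values of $x$. For $|q|\ll|x|\ll1$, a slice is the zero set of the function $G-qF/x$ of $z$. This function has a single Morse critical point near the node. Its critical value is $c_0u+c_1x-c_2q/x$ plus smaller terms, with $c_0c_1c_2\ne0$. Exactly two of these slices are therefore singular, at points
\[
x_+\asymp u,\qquad x_-\asymp q/u.
\]
In the annulus between them, the slices contain the sphere $\delta$. These spheres sweep out a $3$-sphere $\eta$ over a path from $x_-$ to $x_+$. They sweep out a tube $\theta\cong S^1\times S^2$ over a circle in the annulus. Identifying cycles with their Poincar\'e duals, we have $\Res\eta=\pm\delta$ and $\eta\cdot\theta=\pm2$.

When $w$ goes once around $0$, the ratio $x_-/x_+\asymp q/u^2$ winds $p-2\kappa$ times. The orientation of $\delta$ is preserved, since $\kappa$ is even. Thus the monodromy logarithm $N_w$ of the arc satisfies
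\[
N_w\eta=\pm(p-2\kappa)\theta.
\]
By \eqref{eq:ineq} we have $\|\Omega\|^2\asymp\log|w|^{-1}$, and so $N_w^2=0$. Moreover $\int_\theta\Omega\to0$, because $\int_\delta\Omega_{S_0}=0$. Hence the class of $\eta$ in $\gr^W_4$ has type $(2,2)$. The $\mathrm{SL}_2$-orbit theorem \cite{Sch} now gives
\[
\|\eta\|^2\sim\frac{\log|w|^{-1}}{2\pi}\,|\eta\cdot N_w\eta|=\frac{2(p-2\kappa)}{2\pi}\log|w|^{-1}.
\]
As $\|\delta\|^2=2$, the left side of \eqref{eq:ineq} is asymptotic to $\frac{p-2\kappa}{2\pi}\log|w|^{-1}$. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:K3}
We have $S'\cong S$ also for $n=3$.
\end{prop}

\begin{proof}
Rescale $j$ so that it takes one vanishing cycle to a root. It is then an isometry, so by Lemma \ref{lem:root} it takes every vanishing cycle to a root. The vanishing cycles generate $H^2_\prim(S,\ZZ)$. Thus $H^2_\prim(S',\ZZ)$ is an even overlattice of $H^2_\prim(S,\ZZ)$.

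The latter has discriminant group $\ZZ/4$. The element of order two has square $-1$ modulo $2\ZZ$, so there is no proper even overlattice. Hence $j$ is a Hodge isometry of primitive lattices, and $S'$ has degree four. Since $\operatorname{Aut}(\ZZ/4)=\{\pm1\}$, one of $\pm j$ extends to $H^2$ and preserves the polarization. The Torelli theorem for K3 surfaces gives $S'\cong S$.
\end{proof}

\section{Reconstruction of the equation}\label{sec:equation}

We now have $S'=S$ for every $n\ge3$.

\subsection{Weighted equations}

\begin{prop}\label{prop:equations}
The Hodge partner has a Tyurin model of the form \eqref{eq:model}, with data $F',g',h'_j,k'_j$ and with $g'=g$ at $t=0$.
\end{prop}

\begin{proof}
\emph{Step 1: making $S$ ample on each component.} Let $V$ be $V_1$ or $V_2$. Suppose that $N_{S/V}=\cO_S(r)$ with $r\le0$. As $K_V=-S$ is not nef, there is an extremal contraction $\varphi\colon V\to V^+$ for which $S$ is relatively ample. No curve in $S$ is contracted, so $\varphi|_S$ is finite and $\dim V^+\ge n-1$.

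If $\dim V^+=n-1$, the general fibre is a rational curve meeting $S$ twice. This gives a nontrivial birational involution of $S$, which is impossible. So $\varphi$ is birational. Since $R^1\varphi_*\cO_V(-S)=R^1\varphi_*\omega_V=0$, it embeds $S$ in $V^+$. The pair $(V^+,S)$ is crepant to $(V,S)$, and is therefore plt. By Lemma \ref{lem:smooth}, $V^+$ is smooth along $S$.

We can thus repeat the argument. The Picard number drops each time, so we reach $r>0$. Then $S$ is nef and big, hence semiample, and the associated contraction is an isomorphism near $S$. We obtain birational morphisms $V_i\to V_i'$ to Fano varieties with canonical singularities. Each $V'_i$ is smooth along the ample anticanonical divisor $S$, whose normal bundle is $\cO_S(r_i)$.

\emph{Step 2: contracting the family.} Let $Y_0'=V_1'\cup_SV_2'$. The bundles $\cO_{V_1'}(r_2S)$ and $\cO_{V_2'}(r_1S)$ glue to an ample line bundle on $Y'_0$. The derived pushforward of $\cO_{Y_0}$ is $\cO_{Y_0'}$. Since $H^i(V_j,\cO)=0$ for $i>0$ and $n\geq3$, we have $H^2(Y_0,\cO)=0$.

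So the pullback of this line bundle lifts to $\cY$, and so do the sections of its large powers. They define a crepant contraction $\cY\to\cY'$ with special fibre $Y'_0$. Let $\mathcal L$ be the resulting ample bundle on $\cY'$.

\emph{Step 3: lifting the coordinates.} We lift generators and relations, as in \cite{Mori}. Let $\widehat\cY$ be the formal completion of $\cY'$ along $S$. The kernel of $\cO_{\widehat\cY}^*\to\cO_S^*$ is uniquely divisible. So the root $\cO_S(1)$ of $\mathcal L|_S$ extends uniquely to a root $\cO(1)$ of $\mathcal L$ on $\widehat\cY$. On the completion of $V_i'$ we have $\cO(r_i)\cong\cO(S)$.

Put $A=\bigoplus_mH^0(\widehat\cY,\cO(m))$. As $H^1(S,\cO(m))=0$ for all $m$, sections lift through all infinitesimal neighbourhoods. Thus $A$ is flat over $\Bbbk[[t]]$, and
\[
A/tA=\Bbbk[z,x,y]\Big/\Big(xy,\ g+\sum x^jh'_j+\sum y^jk'_j\Big),
\]
where $x$ and $y$ are the equations of $S$ in the two components. Sections of powers of $\mathcal L$ on $V'_i$ agree with sections on its completion, because $S$ is ample and $V'_i$ is Cohen--Macaulay. Hence $\operatorname{Proj}A$ is the base change of $\cY'$. Neither component is a cone over $S$, so $r_i\le e$.

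Lift the two relations to $A$, and choose a complement to the multiples of $g$ among the forms in $z$ of degree $r_1+r_2$. Order by order in $t$, we change $x$ and $y$ and subtract multiples of the second relation. This brings the first relation to the form $xy=\psi(z,t)$, with $\psi$ in the chosen complement. We have $\psi\ne0$ because the generic fibre is irreducible, so $\psi=t^\ell F'$.

Finally, use the first relation to remove the monomials divisible by $xy$ from the second. By Artin approximation, the result may be taken over the henselization.
\end{proof}

We have $\Omega'=\lambda\,\Omega^{\mathrm{res}}$, where $\Omega^{\mathrm{res}}$ is the residue form of this model and $\lambda$ is a unit. By \eqref{eq:vol}, $|\lambda|$ is constant on $t=0$. So $\lambda|_{t=0}$ is a constant $\lambda_0$, and $j=\lambda_0\cdot\mathrm{id}$. Put
\[
c=\ell/a,\qquad d=r_1+r_2\le2e.
\]
By Lemma \ref{lem:res}, the function $f$ of \eqref{eq:f} takes the same value on the residues of the two families. That value has order exactly $a$ in $t$, and it is $O(t^\ell)$. Therefore
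\begin{equation}\label{eq:c}
c\le1.
\end{equation}
Fix a very general $g$, and compare the constant terms in Proposition \ref{prop:neck}(1). This gives
\begin{equation}\label{eq:Phi}
M(F')+\phi(V_1')+\phi(V_2')=c\,\big(M(F)+\phi(Q)+\text{const}\big).
\end{equation}

\subsection{Rigidity of the linear system}

\begin{lem}\label{lem:linear}
Let $F\mapsto F'$ be a nonconstant, possibly multivalued, algebraic map from $|(e+1)H|$ to $|dH|$ on $S$, where $d\le2e$. Suppose that
\[
dd^cM(F')\le c\,dd^cM(F)
\]
on a dense Zariski open set, with $0<c\le1$. Then $c=1$, and $F'=F_0F$ up to scalars, for a fixed form $F_0$.
\end{lem}

\begin{proof}
Normalize $dd^c$ so that $dd^c\log|w|^2$ is the Dirac mass. Let $\Lambda\subset|(e+1)H|$ be a general line. The map gives a smooth projective curve $\Gamma$, with nonconstant morphisms $\pi\colon\Gamma\to\Lambda$ and $\psi\colon\Gamma\to|dH|$.

The measure $\nu'=dd^cM(F')$ on $\Gamma$ is the $\mu$-average, over $z\in S$, of the divisors $\{F'(z)=0\}$. It has no atoms, and its mass is $\deg\psi^*\cO(1)$. In the same way, $\nu=dd^cM(F)$ is a probability measure on $\Lambda$. We have $\nu'\le c\,\pi^*\nu$ on all of $\Gamma$, so
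\begin{equation}\label{eq:deg}
\deg\psi^*\cO(1)\le c\deg\pi.
\end{equation}

\emph{Step 1: $\psi$ is at least as ramified as $\pi$.} Let $w$ be a coordinate at a point where $\pi$ has local degree $p$. The members of $\Lambda$ are smooth or nodal, so $\|F\|^{-2+\epsilon}$ is integrable on $S$ for each of them. It follows that a disc of radius $\rho$ in $\Lambda$ has $\nu$-mass $O(\rho^{2-\epsilon})$. Hence
\[
\nu'\{|w|<\rho\}=O(\rho^{2p-\epsilon})\qquad\text{for every }\epsilon>0.
\]
Take a general point of a component of the divisor of $F'_{w=0}$. Choose coordinates $(\zeta,z')$ on $S$ in which this component is $\zeta=0$. By Weierstrass preparation and Puiseux's theorem,
\[
F'_w=\text{unit}\cdot\prod_i(\zeta-\zeta_i(w,z')).
\]
Each root is either zero or of the form $\xi(z')w^\alpha+\cdots$ with $\xi\neq0$. As $w$ runs over $|w|<\rho$, such a root sweeps out a subset of $S$ of measure $\gtrsim\rho^{2\alpha}$. So $\alpha\ge p$.

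Consequently the coefficients of $w^i$ in $F'_w/F'_{w=0}$, for $i<p$, have no poles on $S$. They are therefore constant. Thus $d\psi$ vanishes to order at least $p-1$.

\emph{Step 2: the map is linear.} Compose $\psi$ with a general projection to $\PP^1$, and compare with $\pi$ by the Riemann--Hurwitz formula. Step 1 gives $\deg\psi^*\cO(1)\ge\deg\pi$. By \eqref{eq:deg}, we get $c=1$ and $\nu'=\pi^*\nu$, and the projection has exactly the same ramification as $\pi$.

If $\psi(\Gamma)$ were not a line, a general projection would have further ramification. So a local branch of $F\mapsto F'$ takes lines to lines. It is an immersion, since it preserves the positive form $dd^cM$. By the local form of the fundamental theorem of projective geometry, it is induced by an injective linear map
\[
A\colon H^0(S,\cO(e+1))\to H^0(S,\cO(d)).
\]

\emph{Step 3: $A$ is a multiplication.} Fix a general $F_2$. The equality $\nu'=\pi^*\nu$ says that $F_1/F_2$ and $AF_1/AF_2$ have the same distribution under $\mu$. This holds for general $F_1$, and so for all $F_1$. Consider the two rational maps from $S$ to $H^0(S,\cO(e+1))^\vee$ given by these ratios. They push $\mu$ forward to measures with the same Fourier transform. The two measures are equal, so the two images have the same closure.

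The first map is birational onto its image. Hence there is a dominant rational map $\sigma\colon S\dashrightarrow S$ with $AF=F_0\cdot\sigma^*F$. Here we use $\Pic S=\ZZ H$, and represent $\sigma$ by forms of some degree $m\geq1$ without a common factor. Then $m(e+1)\le d\le2e$, so $m=1$. Thus $\sigma$ is a linear automorphism of $S$, and so it is the identity.
\end{proof}

\begin{prop}\label{prop:weights}
We have $\ell=a$. After exchanging the components if necessary, $(r_1,r_2)=(1,e)$. The divisor of $F'$ on $S$ is $C$, and $Q'=V_1'$ is a general smooth hypersurface of degree $e$.
\end{prop}

\begin{proof}
Choose general algebraic slices for the coordinate changes. The data at $t=0$ then give a multivalued algebraic map
\begin{equation}\label{eq:map}
P(1)\times|(e+1)H|\dashrightarrow P(r_1)\times P(r_2)\times|dH|.
\end{equation}
The left side of \eqref{eq:Phi} is pluriharmonic along its fibres. By Lemma \ref{lem:limit}(3), the map is generically finite.

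Put $s_k=\binom{k+e-1}{e-1}$ and $\sigma_k=s_1+\dots+s_k$, with $\sigma_0=0$. Write $p(r)=\dim P(r)$. Then
\[
p(1)=s_e-e-1,\qquad p(r)\le\sigma_{e-r},\qquad \dim|(e+1)H|=s_{e+1}-e-1.
\]
Also $\sigma_{e-2}=s_e-s_{e-1}-1<\frac12s_e$ and $s_{e+1}=\frac{2e}{e+1}s_e>\frac32s_e$. Since $e\ge4$, we have $s_{e-1}>2e$. It follows that
\begin{equation}\label{eq:count}
\sigma_{e-2}+\sigma_1<p(1),\qquad p(1)+\sigma_{e-2}<\dim|(e+1)H|.
\end{equation}

If $r_1=r_2=1$, the target of \eqref{eq:map} has dimension at most $2p(1)+\sigma_{e-2}$. This is smaller than the dimension of the source, which is impossible. So $p(r_1)+p(r_2)\le p(1)+\sigma_{e-2}<\dim|(e+1)H|$. Therefore, for fixed general $Q$, the map $F\mapsto F'$ is nonconstant.

By \eqref{eq:Phi} and Lemma \ref{lem:psh}, it satisfies $dd^cM(F')\le c\,dd^cM(F)$. By \eqref{eq:c} and Lemma \ref{lem:linear}, we get $c=1$ and $F'=F_0F$. In particular $d\ge e+1$.

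Now fix $F$ and vary $Q$. Put $\alpha=e-r_1$, $\beta=e-r_2$ and $\gamma=d-e-1$, so that $\alpha+\beta+\gamma=e-1$. Generic finiteness gives
\[
p(1)\le p(r_1)+p(r_2)+s_\gamma-1.
\]
Suppose that $r_1,r_2\ge2$. If $\gamma=e-1$, the right side is $s_{e-1}-1<p(1)$. Otherwise $\alpha,\beta,\gamma\le e-2$. By convexity of $k\mapsto\sigma_k$, the right side is then at most
\[
\sigma_\alpha+\sigma_\beta+\sigma_\gamma\le\sigma_{e-2}+\sigma_1<p(1).
\]
Both cases are impossible. So we may assume $r_1=1$, and then $d\ge e+1$ forces $r_2=e$. Hence $F_0$ is a constant, and $Q\mapsto Q'$ is a generically finite self-correspondence of $P(1)$. It is therefore dominant.
\end{proof}

\subsection{Proof of Theorem \ref{thm:family}}
Since $r_2=e$, we can eliminate $y$. After rescaling $F'$, our model of the Hodge partner is a family of smooth hypersurfaces
\[
xG'_t=t^aF'_t,
\]
with boundary data $(Q',S,C)$.

\emph{Step 1: the boundary data agree.} The map $\iota$ induces an isomorphism of the variations $\gr^W_n$ over $Z'$. By \eqref{eq:gr} and semisimplicity, $H^n_\prim(Q)\cong H^n_\prim(Q')$ as complex variations. Both families dominate the moduli space of hypersurfaces of degree $e$ in $\PP^e$. Their general members therefore have isomorphic infinitesimal variations of Hodge structure.

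Donagi's theorem, in its variational form, says that the infinitesimal variation determines a general hypersurface when the degree is at least four and is coprime to the number of variables (\cite{Don}; see \cite[\S6.3]{V03}). So $Q'\cong Q$. The copy of $S$ in $Q'$ becomes a hyperplane section $\{x'=0\}$ of $Q$.

Along the directions in $Z'$ that fix $g$, the Kodaira--Spencer classes of $Q$ fill the subspace $x\Jac(G)_{e-1}$ of $\Jac(G)_e$. These directions also fix the section $\{x'=0\}$. So
\[
x\Jac(G)_{e-1}\subset x'\Jac(G)_{e-1}.
\]
Suppose that $x'$ is not proportional to $x$, and reduce modulo $x'$. The degree $e$ part of the Jacobian ideal of $G$ then has dimension at most $e(e+1)$. But it contains all multiples of $x$, as well as the irreducible form $G|_{x'=0}$. These span a space of dimension $s_{e-1}+1>e(e+1)$, a contradiction.

So the isomorphism $Q'\cong Q$ preserves $S$. It is the identity on $S$, which has no other automorphisms. Hence $(Q',S,C)\cong(Q,S,C)$.

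\emph{Step 2: the hypersurfaces agree.} In the space of forms of degree $n+2$, blow up the locus of forms with a linear factor. Its normal space at $xG$ is $H^0(S,\cO(e+1))$. The family $X_{q,\beta}$, for $\beta\in\cN$, is a transversal slice to the action of $\mathrm{GL}_{n+2}$ on this blowup. By Step 1, the fibre of our model at $(t,\beta)$ is therefore isomorphic to $X_{q',\beta'}$, where
\[
q'=q\cdot\text{unit},\qquad\beta'=\beta+O(t).
\]
By Lemma \ref{lem:res}, the residues of $X_{q,\beta}$ and $X_{q',\beta'}$ are proportional. So \eqref{eq:f} gives $q'/q\to1$ as $t\to0$.

Choose $\tau'=\frac1{2\pi i}\log q'$ with $\tau'-\tau\to0$. Identify the cohomology of the two hypersurfaces by parallel transport along the short path from $(\tau,\beta)$ to $(\tau',\beta')$. Then $\iota$ becomes a constant automorphism of $\TT$ which commutes with $N$, and
\[
\iota(\Omega_{q,\beta})=\text{unit}\cdot\Omega_{q',\beta'}.
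\]
Apply $e^{-\tau N}$ and let $t\to0$. This shows that $\Olim(\beta)$ is an eigenvector of $\iota$ for every $\beta\in\cN$. The eigenvalue is constant by continuity. By Lemma \ref{lem:limit}(1), $\iota$ is a scalar. So $[\Omega_{q,\beta}]=[\Omega_{q',\beta'}]$ in $\PP(\TT)$.

As $\operatorname{Im}\tau_0\to\infty$, the maps $(\tau,\beta)\mapsto[e^{-\tau_0N}\Omega(\tau_0+\tau,\beta)]$ converge locally uniformly to the immersion of Lemma \ref{lem:limit}(2). They are therefore injective on a fixed small polydisc. It follows that $(q',\beta')=(q,\beta)$ for small $t\ne0$.

The slice $\cN$ passes through an arbitrary general point of $Z$. So the two families have isomorphic fibres over an analytically open set of parameters, and hence over a Zariski open set. Undoing the crepant modifications, we obtain $Y_b\cong X_b$ for general $b$. \qed

\section{Torelli theorems}\label{sec:final}

\begin{thm}\label{thm:torelli}
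Let $n\ge3$, let $X$ be a very general hypersurface of degree $n+2$ in $\PP^{n+1}$, and let $Y$ be a Calabi--Yau variety of dimension $n$. If there is a nonzero morphism of Hodge structures $H^n_\prim(X,\QQ)\to H^n(\widetilde Y,\QQ)$, then $Y\cong X$.
\end{thm}

\begin{proof}
Calabi--Yau varieties with resolutions fall into countably many algebraic families. Consider the triples consisting of a point of $U_n$, a member of one of these families, and a nonzero morphism of Hodge structures. By \cite{CDK}, they are parametrized by countably many algebraic varieties. We stratify these into smooth irreducible pieces $B$.

Suppose that $B$ dominates $U_n$. The morphism is flat over $B$. By irreducibility of $\TT$, it is injective and multiplies $\langle\,,\rangle$ by a constant. It is algebraic on the Hodge bundles, since the Gauss--Manin connections have regular singularities. After rescaling, the image of $\Omega$ therefore makes the family a Hodge partner. By Theorem \ref{thm:family}, $Y_b\cong X_b$ on a dense open subset of $B$.

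Repeat this on the complement, by noetherian induction. A very general $X$ avoids the images of the countably many strata that do not dominate $U_n$.
\end{proof}

For the derived category we first check that a partner has no intermediate holomorphic forms. The use of objects of nonzero rank is due to Abuaf \cite{Abu}.

\begin{lem}\label{lem:strict}
Let $X\subset\PP^{n+1}$ be smooth of degree $n+2$, with $n\ge3$. Let $\Psi\colon D^b(X)\to D^b(Y)$ be an equivalence, with $Y$ smooth and projective. Then $\dim Y=n$, $\omega_Y\cong\cO_Y$, and $H^i(Y,\cO_Y)=0$ for $0<i<n$.
\end{lem}

\begin{proof}
The first two assertions follow by comparing Serre functors. Let $E=\Psi^{-1}(\cO_y)$ for a point $y\in Y$. The rank of $\Psi(\cO_X(m))$ is $\chi(\cO_X(m),E)$.

Suppose that this vanishes for all $m$. Then $\operatorname{ch}(E)$ is orthogonal to the powers of $H$, so it is a primitive Hodge class of middle degree. Since $\chi(E,E)=0$, the Hodge--Riemann relations give $\operatorname{ch}(E)=0$. This contradicts $\chi(\Psi^{-1}(\cO_Y),E)=1$.

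So some $\mathcal E=\Psi(\cO_X(m))$ has nonzero rank. The trace then exhibits $H^i(Y,\cO_Y)$ as a summand of $\operatorname{Ext}^i(\mathcal E,\mathcal E)=H^i(X,\cO_X)$.
\end{proof}

\begin{thm}\label{thm:derived}
Let $X\subset\PP^{n+1}$ be a smooth hypersurface of degree $n+2$, with $n\ge3$. Every smooth projective variety $Y$ with $D^b(Y)\simeq D^b(X)$ is isomorphic to $X$.
\end{thm}

\begin{proof}
By Orlov's theorem \cite{Orl}, the equivalence has a Fourier--Mukai kernel. By Lemma \ref{lem:strict} and the Hochschild--Kostant--Rosenberg decomposition, $\mathrm{HH}^2(Y)=H^1(Y,T_Y)$. The same holds for $X$. By the Bogomolov--Tian--Todorov theorem and $H^2(Y,\cO_Y)=0$, the variety $Y$ lies in a versal projective family over a smooth base. The family over $U_n$ is versal for $X$.

We use the following deformation theorem (\cite[Theorem 1.7(i)]{LZ}, applied to the whole derived categories; see also \cite{Morimura}). Suppose that two smooth projective polarized families over smooth bases have derived equivalent fibres at given points, and that the tangent space of each base surjects onto $\mathrm{HH}^2$ of that fibre. Then the kernel extends to a family of equivalence kernels over a smooth irreducible pointed variety $(B,0)$ which is smooth over both bases.

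The Mukai vectors of these kernels give a flat isomorphism $H^*(X_b,\CC)\to H^*(Y_b,\CC)$, which is algebraic on de Rham cohomology. It preserves the Mukai pairing and the grading by $p-q$. It therefore takes $\Omega_b$ to a holomorphic $n$-form $\Omega'_b$ on $Y_b$ with $\|\Omega'_b\|=\|\Omega_b\|$. So $\{Y_b\}$ is a Hodge partner, and Theorem \ref{thm:family} gives $Y_b\cong X_b$ for general $b$.

These varieties have Picard number one, so the isomorphisms respect suitable multiples of the polarizations. The fibres $X_0=X$ and $Y_0=Y$ are smooth and not ruled. Applying the Matsusaka--Mumford theorem \cite{MM} to a general curve through $0$, we conclude that $Y\cong X$.
\end{proof}

\end{document}
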